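\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GA}{GA}
\DeclareMathOperator{\TA}{TA}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title[Infinite generation of polynomial automorphism groups]
{Infinite generation of polynomial automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

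\begin{abstract}
We construct an obstruction to generating a group of polynomial automorphisms by
elements of bounded degree. We use it to show that over a field of positive
characteristic the tame automorphism group in $n\geq 3$ variables is not generated by the
affine group and finitely many other elements. This proves a conjecture of Maubach and
Willems. We also show that the full automorphism group of the ring
$\Z[x_1,\ldots,x_n]$ is not finitely generated.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Let $R$ be a nonzero commutative ring with $1$, and let $\GA_n(R)$ be the automorphism group of the
$R$-algebra $R[x_1,\ldots,x_n]$. The \emph{degree} of $g\in\GA_n(R)$ is the largest
degree of the polynomials $g(x_i)$. An automorphism is \emph{elementary} if it adds to one
variable a polynomial in the other variables and fixes those other variables. For
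$f\in R[x_2,\ldots,x_n]$ we write $e(f)$ for the elementary automorphism
$x_1\mapsto x_1+f$. The \emph{tame group} $\TA_n(R)$ is generated by the elementary automorphisms
and the affine group $\Aff_n(R)\cong R^n\rtimes\GL_n(R)$.

Derksen proved that if $k$ is a field of characteristic zero and $n\geq 3$, then $\Aff_n(k)$ and the single element $e(x_2^2)$ generate
$\TA_n(k)$. Maubach and Willems~\cite{MW} conjectured that over a finite field no finite set
can play the role of $e(x_2^2)$. We prove this conjecture in the following stronger form.

\begin{Theorem}\label{thm:main}
Let $k$ be a field of characteristic $p>0$, let $n\geq 3$ and $d\geq 1$, and let $q$ be a power of $p$
with $(n-1)q>nd$. Then the group generated by all tame automorphisms of degree at most $d$
does not contain
$$e\big((x_2x_3\cdots x_n)^{q-1}\big).$$
In particular, $\TA_n(k)$ is not generated by $\Aff_n(k)$ and a finite set.
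\end{Theorem}

This determines the rings over which a theorem of Derksen's type holds.

\begin{Corollary}\label{cor:rings}
For $n\geq 3$ the following conditions on $R$ are equivalent:
\begin{itemize}
\item[(a)] $\TA_n(R)$ is generated by $\Aff_n(R)$ and one more element;
\item[(b)] $\TA_n(R)$ has a generating set of bounded degree;
\item[(c)] $R$ is a $\Q$-algebra.
\end{itemize}
\end{Corollary}

\subsection{Generators of $\TA_n(R)$: history of the problem}
In two variables every automorphism over a field is tame, by the theorem of Jung~\cite{Ju} and
van der Kulk~\cite{vdK}. The group $\GA_2(k)$ is an amalgamated product of the affine and triangular
groups, and it follows that it has no generating set of bounded degree. Derksen's theorem
\cite[Theorem~5.2.1]{vdE} showed that higher dimensions behave differently.
In characteristic zero many other automorphisms are now known to generate, together with
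$\Aff_n(k)$, a group containing $\TA_n(k)$. They are called \emph{co-tame}; see the papers of
Bodnarchuk~\cite{Bo} and of Edo and Lewis~\cite{EL}.

Derksen's argument requires division by integers. Maubach and Willems~\cite{MW} showed that his
statement can fail in positive characteristic, and they gave an infinite set of elementary automorphisms which
generates the tame group of a finite field $k$ together with $\Aff_n(k)$. They also found one automorphism which, together with $\Aff_n(k)$,
generates a group inducing the same permutations of $K^n$ as $\TA_n(k)$ for every
finite field $K\supseteq k$. So these permutations cannot be used to prove their conjecture.
Invariants which survive the addition of a variable are of no use either:
for finite $k$ the group $\TA_n(k)$ lies in a finitely generated subgroup of $\TA_{n+1}(k)$
(see Kuroda~\cite{Ku} and Lemma~\ref{lem:spare} below).

The problem is also related to Kazhdan's property $(T)$. Caprace and Kassabov~\cite{CK}
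constructed Kazhdan subgroups of tame groups over finite prime fields which have infinitely many alternating quotients.
One may therefore ask whether the tame group itself is Kazhdan when $n$ is large.
Theorem~\ref{thm:main} shows that it never is.

\subsection{About the proof of Theorem~\ref{thm:main}}
No presentation of $\TA_n(k)$ is known in general, so we need an invariant which is
computed from an automorphism itself and not from a factorization of it. We borrow one from the theory of
volume preserving diffeomorphisms. If $g$ has Jacobian $1$ and $\eta=x_1\,dx_2\wedge\cdots\wedge dx_n$,
then $g(\eta)-\eta$ is a closed form. Its de Rham class is the analogue of the classical
\emph{flux} (see~\cite{Ba}, and \cite{KM} for flux as a crossed homomorphism).

Over a field of characteristic zero this class vanishes. In characteristic $p$, however, the de Rham cohomology of
affine space is infinite dimensional, and the iterates of the Cartier operator $C$ define an
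ascending chain of subspaces which is invariant under all automorphisms. Since flux is a cocycle, we get an
ascending chain of subgroups. We show that the flux of a tame automorphism is killed by a power of $C$ which depends only on its degree.
On the other hand, the flux of $e((x_2\cdots x_n)^{p^j-1})$ is not killed by $C^j$.

\subsection{Beyond tame automorphisms}
The method applies to many automorphisms which are not known to be tame, including all
reductions of automorphisms defined in characteristic zero. This gives a result on the full
automorphism group.

\begin{Theorem}\label{thm:full}
Let $R$ be a domain of characteristic zero which does not contain $\Q$, and let $n\geq 3$.
Then no subset of $\GA_n(R)$ of bounded degree generates a group containing $\TA_n(R)$.
In particular, the group $\Aut(\Z[x_1,\ldots,x_n])$ is not finitely generated.
\end{Theorem}

We do not prove the corresponding statement for the full group $\GA_n(k)$ in characteristic $p$;
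subsection~\ref{sec:concluding} explains what is missing.

Over an infinite field our obstruction also gives an exact substitute for Derksen's theorem.
Fix a prime $p$. The \emph{level} of a monomial $x_2^{b_2}\cdots x_n^{b_n}$ is the largest $j$ such that $p^j$
divides all the numbers $b_2+1,\ldots,b_n+1$. The level $\lev(f)$ of a polynomial $f$ in $x_2,\ldots,x_n$
is the largest level of a monomial occurring in $f$, with $\lev(0)=0$.

\begin{Theorem}\label{thm:exact}
Let $k$ be an infinite field of characteristic $p>0$, and let $n\geq 3$. Put
$$D_0=\big\la \Aff_n(k),\, e(x_2x_3)\big\ra,\qquad
D_j=\big\la \Aff_n(k),\, e\big(x_2^{p^j}(x_2\cdots x_n)^{p^j-1}\big)\big\ra\quad (j\geq 1).$$
Assume that $(p,n,j)\neq(2,3,0)$. Then $e(f)\in D_j$ if and only if $\lev(f)\leq j$.
In particular, $D_1\subset D_2\subset\cdots$ is a strictly ascending chain with union $\TA_n(k)$.
\end{Theorem}

\subsection{Organization of the paper}
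Section~2 defines the flux cocycle and illustrates it over $\Z$. Section~3
describes the filtration given by the Cartier operator. Section~4 contains the main criterion
and the proofs of Theorems~\ref{thm:main} and~\ref{thm:full}. Corollary~\ref{cor:rings} and
Theorem~\ref{thm:exact} are proved in Section~5.

\section{Differential forms and the flux cocycle}

From now on $n\geq 3$. Differential forms are taken relative to the ring of
coefficients. We put
$$\theta=dx_2\wedge\cdots\wedge dx_n,\qquad \eta=x_1\theta,\qquad \omega=d\eta=dx_1\wedge\cdots\wedge dx_n.$$

\subsection{Polynomial forms}
Let $\xi_i=dx_i/x_i$. For $I=\{i_1<\cdots<i_r\}$ let $\xi_I=\xi_{i_1}\wedge\cdots\wedge\xi_{i_r}$, and for
$a\in\Z_{\geq 0}^n$ let
$$x^a=x_1^{a_1}\cdots x_n^{a_n},\qquad |a|=a_1+\cdots+a_n,\qquad \xi(a)=a_1\xi_1+\cdots+a_n\xi_n.$$
An $r$-form $\alpha$ with coefficients in $R[x_1,\ldots,x_n]$ has a unique expression as a finite sum
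\begin{equation}\label{eq:components}
\alpha=\sum_a x^a\beta_a,
\end{equation}
where $\beta_a$ is an $R$-linear combination of those $\xi_I$ for which $|I|=r$ and $a_i\geq 1$ for all $i\in I$.
We call $x^a\beta_a$ the \emph{component} of $\alpha$ at $a$. An integer is said to divide $a$ if it divides every $a_i$.

\begin{Lemma}\label{lem:forms}
Let $\alpha=\sum x^a\beta_a$ be a polynomial $(n-1)$-form.
\begin{itemize}
\item[(a)] $\alpha$ is closed if and only if $\xi(a)\wedge\beta_a=0$ for all $a$.
\item[(b)] If $\alpha$ is closed, then $a_ix^a\beta_a$ is the differential of a polynomial form, for all $a$ and $i$.
\item[(c)] If $\beta_a\neq 0$ and a positive integer $q$ divides $a$, then $|a|\geq (n-1)q$.
\end{itemize}
\end{Lemma}

\begin{proof}
The forms $\xi_i$ are closed. So for every $R$-linear combination $\beta$ of the $\xi_I$ we have
\begin{equation}\label{eq:d}
d(x^a\beta)=x^a\,\xi(a)\wedge\beta,
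\end{equation}
which gives (a). Let $\iota$ be contraction with the vector field $x_i\,\partial/\partial x_i$.
Applying $\iota$ to the equality $\xi(a)\wedge\beta_a=0$ we get $a_i\beta_a=\xi(a)\wedge\iota\beta_a$.
Hence $a_ix^a\beta_a=d(x^a\iota\beta_a)$, which gives (b). Finally, if $\beta_a\neq 0$, then at least $n-1$ entries of $a$ are positive,
and (c) follows.
\end{proof}

\subsection{The cocycle}
Let $A$ be either the $R$-algebra $R[x_1,\ldots,x_n]$ or, when $R$ is a field, the field $R(x_1,\ldots,x_n)$.
Automorphisms of $A$ over $R$ act on differential forms. Denote by $\V(A)$ the group of those $g$ for which
$g(\omega)=J(g)\omega$ with $J(g)\in R^\times$. The map $J:\V(A)\to R^\times$ is a homomorphism, so the formula
$$g*\alpha=J(g)^{-1}g(\alpha)$$
defines an action of $\V(A)$ on forms. This action commutes with $d$ and fixes $\omega$.
The Jacobian of a polynomial automorphism is a unit of $R[x_1,\ldots,x_n]$. Thus
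$\V(R[x_1,\ldots,x_n])=\GA_n(R)$ whenever $R$ is a domain.

\begin{Definition}
The \emph{flux} of $g\in\V(A)$ is the $(n-1)$-form $\Fl(g)=g*\eta-\eta$.
\end{Definition}

For example,
\begin{equation}\label{eq:elem}
\Fl(e(f))=f\theta .
\end{equation}

\begin{Lemma}\label{lem:flux}
The following hold:
\begin{itemize}
\item[(a)] $\Fl(g)$ is closed for every $g\in \V(A)$.
\item[(b)] If $N$ is an additive group of $(n-1)$-forms which is invariant under the action $*$, then
$\{g\in\V(A):\Fl(g)\in N\}$ is a subgroup of $\V(A)$.
\item[(c)] If $g\in\V(A)$ is a polynomial automorphism of degree at most $d$, then the component of $\Fl(g)$ at $a$
vanishes whenever $|a|>nd$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $d\Fl(g)=g*\omega-\omega=0$, which is (a). Part (b) follows from the identities
$$\Fl(gh)=\Fl(g)+g*\Fl(h),\qquad \Fl(g^{-1})=-\,g^{-1}*\Fl(g).$$
For (c), give each $x_i$ and each $dx_i$ weight $1$. The component at $a$ has weight $|a|$, while all terms of
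$\eta$ and of $g(\eta)=g(x_1)\,dg(x_2)\wedge\cdots\wedge dg(x_n)$ have weight at most $nd$.
\end{proof}

\subsection{The case of the integers}\label{sec:Z}
The lemmas above already show that $\GA_n(\Z)$ has no generating set of bounded degree.
This argument is not needed later, but it is the model for the general one.

Fix $d\geq 1$, and let $N$ be the group of polynomial $(n-1)$-forms $\alpha$ over $\Z$ such that $(nd)!\,\alpha$ is exact.
It is invariant under $\GA_n(\Z)$. If $g$ has degree at most $d$ and the component of $\Fl(g)$ at $a$ is nonzero,
then $1\leq a_i\leq nd$ for some $i$. So $\Fl(g)\in N$ by Lemma~\ref{lem:forms}(b). By Lemma~\ref{lem:flux}(b), the flux of every
element of the group generated by such automorphisms lies in $N$.

Now let $f=(x_2\cdots x_n)^{m-1}$. Then $\Fl(e(f))=x^a\xi_2\wedge\cdots\wedge\xi_n$ with $a=(0,m,\ldots,m)$.
By \eqref{eq:d}, the component at $a$ of an exact form is divisible by $m$. Hence $\Fl(e(f))\notin N$ as soon as $m>(nd)!$.

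\section{The Cartier filtration}

In characteristic $p$ all forms are killed by $p$, and we need a replacement for the order of a cohomology class.
In this section $k$ is a perfect field of characteristic $p>0$ and $F=k(x_1,\ldots,x_n)$.
We write $\Omega^r$ for the space of $r$-forms of $F$ over $k$, and $Z^r\subseteq\Omega^r$ for the subspace of closed forms.

\subsection{The Cartier operator}
We use the following theorem of Cartier~\cite{Ca}; see also \cite[Theorem~7.2]{Ka}.

\begin{Theorem}[Cartier]
There is an additive bijection $\Omega^r\to Z^r/d\Omega^{r-1}$ which, for all $f_0,\ldots,f_r\in F$, sends
$f_0\,df_1\wedge\cdots\wedge df_r$ to the class of
$f_0^p(f_1\cdots f_r)^{p-1}df_1\wedge\cdots\wedge df_r$.
\end{Theorem}

Its inverse defines the \emph{Cartier operator} $C:Z^r\to\Omega^r$. The operator $C$ is additive, and the
following properties are immediate from the theorem:
\begin{itemize}
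\item[(C1)] the kernel of $C$ is the space of exact forms;
\item[(C2)] $C(u^p\alpha)=u\,C(\alpha)$ for $u\in F$ and $\alpha\in Z^r$;
\item[(C3)] $C$ commutes with every automorphism of $F$ over $k$;
\item[(C4)] $C(\xi_I)=\xi_I$.
\end{itemize}
The form $C\alpha$ need not be closed, so $C$ cannot always be iterated.

\begin{Definition}
Let $N_0=d\Omega^{n-2}$ and $N_{j+1}=\{\alpha\in Z^{n-1}: C\alpha\in N_j\}$ for $j\geq 0$.
Let $N_\infty=\bigcup_j N_j$.
\end{Definition}

Thus $\alpha\in N_j$ if and only if the forms $\alpha,C\alpha,\ldots,C^j\alpha$ are successively defined and closed, and
$C^{j+1}\alpha=0$. In particular $N_0\subseteq N_1\subseteq\cdots$. Each $N_j$ is a $k$-subspace, by (C2)
and because $k$ is perfect. Together with (C3), this shows that $N_j$ is invariant under the action $*$ of $\V(F)$.

\subsection{The filtration on polynomial forms}

\begin{Proposition}\label{prop:filtration}
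Let $\alpha=\sum x^a\beta_a$ be a polynomial $(n-1)$-form over $k$.
\begin{itemize}
\item[(a)] $\alpha\in N_\infty$ if and only if
\begin{equation}\label{eq:condition}
\xi(a/p^i)\wedge\beta_a=0\quad\text{for all } i\geq 0 \text{ and all } a \text{ divisible by } p^i.
\end{equation}
\item[(b)] Suppose that $\alpha\in N_\infty$. Then $\alpha\in N_j$ if and only if $\beta_a=0$ for all $a$ divisible by $p^{j+1}$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $\beta_a^{(i)}$ be obtained from $\beta_a$ by replacing each coefficient by its $p^i$-th root, and put
$$\alpha_i=\sum_{p^i\mid a}x^{a/p^i}\beta_a^{(i)}.$$
These are polynomial forms, and $\alpha_0=\alpha$. If $\alpha_i=0$, then $\alpha_{i+1}=0$.
By Lemma~\ref{lem:forms}(c), $\alpha_i=0$ for large $i$.

The equality $\xi(a/p^i)\wedge\beta=0$ is a system of linear equations over the prime field in the
coefficients of $\beta$. So it holds for $\beta_a^{(i)}$ if and only if it holds for $\beta_a$.
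By Lemma~\ref{lem:forms}(a), condition \eqref{eq:condition} therefore says that all the $\alpha_i$ are closed.

We claim that $C\alpha_i=\alpha_{i+1}$ whenever $\alpha_i$ is closed. Let $x^b\beta$ be a component of $\alpha_i$.
If $p$ does not divide $b$, this component is exact by Lemma~\ref{lem:forms}(b), and $C$ kills it.
If $p$ divides $b$, then $C(c\,x^b\xi_I)=c^{1/p}x^{b/p}\xi_I$ for $c\in k$, by (C2) and (C4). This proves the claim.

Consequently $\alpha\in N_j$ if and only if $\alpha_0,\ldots,\alpha_j$ are closed and $\alpha_{j+1}=0$.
Both parts follow.
\end{proof}

\begin{Corollary}\label{cor:level}
Let $f\in k[x_2,\ldots,x_n]$. Then $f\theta\in N_j$ if and only if $\lev(f)\leq j$.
\end{Corollary}

\begin{proof}
We have $x_2^{b_2}\cdots x_n^{b_n}\theta=x^a\xi_2\wedge\cdots\wedge\xi_n$, where $a=(0,b_2+1,\ldots,b_n+1)$.
Condition \eqref{eq:condition} holds because $a_1=0$. Now apply Proposition~\ref{prop:filtration}(b).
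\end{proof}

\begin{Corollary}\label{cor:reduction}
Let $R$ be a domain of characteristic zero and $\pi:R\to k$ a ring homomorphism. Then $\pi$ maps every
closed polynomial $(n-1)$-form over $R$ into $N_\infty$.
\end{Corollary}

\begin{proof}
Let $\sum x^a\beta_a$ be closed over $R$. If $p^i$ divides $a$, then
$p^i\,\xi(a/p^i)\wedge\beta_a=\xi(a)\wedge\beta_a=0$. Since $R$ is torsion-free, \eqref{eq:condition} holds over $R$.
It still holds after applying $\pi$.
\end{proof}

\section{The main criterion}

In the first two subsections $k$ and $F$ are as in Section~3, and we regard $\GA_n(k)$ as a subgroup of $\V(F)$.
By Lemma~\ref{lem:flux}(b) the sets
$$G_j=\{g\in\V(F):\Fl(g)\in N_j\}$$
form an ascending chain of subgroups of $\V(F)$.

\begin{Definition}
An element of $\V(F)$ is \emph{admissible} if it lies in the subgroup $G_\infty=\bigcup_j G_j$.
\end{Definition}

\subsection{Statement and proof of the criterion}
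Let $q>1$ be a power of $p$. For $g\in\GA_n(k)$ denote by $\Phi_q(g)$ the coefficient of the monomial $(x_2\cdots x_n)^{q-1}$ in
the polynomial
$$g(x_1)\cdot\det\left(\frac{\partial g(x_i)}{\partial x_l}\right)_{2\leq i,l\leq n}.$$
Clearly
\begin{equation}\label{eq:phi}
\Phi_q\big(e((x_2\cdots x_n)^{q-1})\big)=1.
\end{equation}

\begin{Theorem}\label{thm:criterion}
Let $d\geq 1$ and $j\geq 0$, put $q=p^{j+1}$, and suppose that $(n-1)q>nd$. Let $H$ be the group generated by all admissible
elements of $\GA_n(k)$ of degree at most $d$. Then $H\subseteq G_j$, and $\Phi_q$ vanishes on $H$.
\end{Theorem}

\begin{proof}
Let $g$ be admissible of degree at most $d$. By Lemmas~\ref{lem:forms}(c) and~\ref{lem:flux}(c), a nonzero component
of $\Fl(g)$ at a vector $a$ divisible by $q$ would give $(n-1)q\leq|a|\leq nd$. So there is no such component,
and $g\in G_j$ by Proposition~\ref{prop:filtration}(b). Since $G_j$ is a group, $H\subseteq G_j$.

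Now take any $g\in H$, and let $a=(0,q,\ldots,q)$. The form $\eta$ has no component at $a$,
so the component of $\Fl(g)$ at $a$ equals
$$J(g)^{-1}\Phi_q(g)\,x^a\,\xi_2\wedge\cdots\wedge\xi_n.$$
It vanishes by Proposition~\ref{prop:filtration}(b).
\end{proof}

\subsection{Examples of admissible automorphisms}

\begin{Proposition}\label{prop:admissible}
An automorphism $g\in\GA_n(k)$ is admissible in each of the following cases:
\begin{itemize}
\item[(a)] $g$ is the image of an element of $\GA_n(R)$ under a homomorphism $R\to k$, where $R$ is a
domain of characteristic zero;
\item[(b)] $g$ is tame;
\item[(c)] for some $r$ with $2\leq r<n$, the automorphism $g$ fixes $x_{r+1},\ldots,x_n$ and is tame as an automorphism
of $K[x_1,\ldots,x_r]$, where $K=k(x_{r+1},\ldots,x_n)$.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) The flux of $g$ is the image of the flux of its preimage in $\GA_n(R)$, and the latter flux is a closed form over $R$.
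So Corollary~\ref{cor:reduction} applies.

(b) The group $\TA_n(k)$ is generated by the diagonal automorphisms, the permutations of the variables and the
automorphisms $e(f)$. Diagonal automorphisms have zero flux. Permutations are defined over $\Z$, so they are admissible by (a).
The $e(f)$ are admissible by \eqref{eq:elem} and Corollary~\ref{cor:level}.

(c) The group $\TA_r(K)$ is generated by the elementary automorphisms over $K$ and the maps $\delta_\lambda:x_1\mapsto\lambda x_1$, $\lambda\in K^\times$.
Conjugation by $\delta_\lambda$ preserves the set of elementary automorphisms. Hence $g=\delta_\lambda g'$, where $g'$ is a product of
elementary automorphisms over $K$. Comparing Jacobians gives $\lambda=J(g)\in k^\times$, so $\delta_\lambda$ is admissible.
Each factor of $g'$ is conjugate by a permutation of $x_1,\ldots,x_r$ to an automorphism $x_1\mapsto x_1+f$ with
$f\in K[x_2,\ldots,x_r]$. This automorphism lies in $\V(F)$ and has flux $f\theta$. It remains to show that $f\theta\in N_\infty$.

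Choose a nonzero $s\in k[x_{r+1},\ldots,x_n]$ such that $sf$ is a polynomial. Choose $q=p^{j+1}$ such that the degree of $f$ in $x_2$ is less than $q-1$.
The polynomial $h=s^qf$ has the same degree in $x_2$ as $f$, so $\lev(h)\leq j$ and $h\theta\in N_j$. By (C2) and induction on $i$,
$$C^i(f\theta)=s^{-q/p^i}\,C^i(h\theta)\qquad (0\leq i\leq j+1),$$
where the right-hand side is closed for $i\leq j$ and zero for $i=j+1$. Thus $f\theta\in N_j$.
\end{proof}

\begin{Remark}
By the theorem of Jung and van der Kulk, case (c) covers every automorphism which fixes $n-2$ of the variables.
So adding Nagata's automorphism, or any finite set of automorphisms of this kind, to the generators in
Theorem~\ref{thm:main} still does not produce all tame automorphisms.
\end{Remark}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:full}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may replace $k$ by its algebraic closure. Since $(n-1)q>nd$, we have $q=p^{j+1}$ with $j\geq 0$.
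By Proposition~\ref{prop:admissible}(b) and Theorem~\ref{thm:criterion}, the function $\Phi_q$ vanishes on the group generated
by the tame automorphisms of degree at most $d$. The result follows from \eqref{eq:phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Some prime $p$ is not invertible in $R$, so there is a homomorphism from $R$ to an algebraically closed field $k$
of characteristic $p$. The induced homomorphism $\GA_n(R)\to\GA_n(k)$ does not increase degrees, and its image consists of admissible elements by
Proposition~\ref{prop:admissible}(a). Given $d\geq 1$, choose a power $q$ of $p$ with $(n-1)q>nd$.
By Theorem~\ref{thm:criterion} and \eqref{eq:phi}, the element $e((x_2\cdots x_n)^{q-1})\in\TA_n(R)$ does not lie in the group generated by
the elements of $\GA_n(R)$ of degree at most $d$.
\end{proof}

\begin{Corollary}
Let $n\geq 3$, and let $\Gamma$ be one of the groups $\TA_n(k)$ with $k$ a finite field, $\TA_n(\Z)$, $\GA_n(\Z)$,
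or the automorphism group of the free associative ring $\Z\la x_1,\ldots,x_n\ra$. Then $\Gamma$ is not finitely generated.
Consequently $\Gamma$ does not have property $(T)$, and it acts on a tree without a global fixed point.
\end{Corollary}

\begin{proof}
Theorems~\ref{thm:main} and~\ref{thm:full} cover the first three groups. The last group maps onto a subgroup of $\GA_n(\Z)$ containing $\TA_n(\Z)$,
so Theorem~\ref{thm:full} covers it as well. A countable group which is not finitely generated has neither property $(T)$
\cite[Theorem~1.3.1]{BHV} nor property (FA) \cite[I.6.1, Theorem~15]{Se}.
\end{proof}

\section{Groups generated by the affine group and one element}

We now turn to the positive results. The substitutions used in this section are of the same kind as those in Derksen's proof
and in \cite{MW,Ku}.

\subsection{Some auxiliary results}
Let $P=R[x_2,\ldots,x_n]$. We extend automorphisms of $P$ to $R[x_1,\ldots,x_n]$ by letting them fix $x_1$.
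Let $D$ be a subgroup of $\GA_n(R)$ containing $\Aff_n(R)$, and put
$$M=M(D)=\{f\in P: e(f)\in D\}.$$

\begin{Lemma}\label{lem:module}
The set $M$ is an additive group. It is stable under multiplication by $R^\times$ and under every automorphism of $P$ which lies in $D$.
If $R$ contains an infinite field $k$, and $\sum_{i=0}^m t^if_i\in M$ for all $t\in k$, then $f_0,\ldots,f_m\in M$.
\end{Lemma}

\begin{proof}
We have $e(f)e(f')=e(f+f')$, and $\sigma e(f)\sigma^{-1}=e(\sigma(f))$ for every automorphism $\sigma$ of $P$.
If $\delta$ is the map $x_1\mapsto cx_1$ with $c\in R^\times$, then $\delta^{-1}e(f)\delta=e(cf)$.
This proves the first two assertions. In the last one $M$ is a $k$-subspace, and it suffices to invert a Vandermonde matrix.
\end{proof}

\begin{Lemma}\label{lem:spare}
Suppose that $x_2x_3\in M$. Then $R[x_3,\ldots,x_n]\subseteq M$, and $D$ contains all elementary automorphisms of $P$.
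In particular, $M$ is stable under them.
\end{Lemma}

\begin{proof}
The constants lie in $M$, and so does $x_2x_i$ for every $i\geq 3$. Suppose that $h\in M\cap R[x_3,\ldots,x_n]$.
Conjugating $e(h)$ by the transposition of $x_1$ and $x_2$, we see that $\sigma:x_2\mapsto x_2+h$ lies in $D$. Hence
$$hx_i=\sigma(x_2x_i)-x_2x_i\in M\qquad(i\geq 3).$$
By induction on the degree, $R[x_3,\ldots,x_n]\subseteq M$. Every elementary automorphism of $P$ is conjugate, by a permutation of
$x_1,\ldots,x_n$, to some $e(h)$ with $h\in R[x_3,\ldots,x_n]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
The implication (a)$\Rightarrow$(b) is trivial.

(b)$\Rightarrow$(c). If $R$ is not a $\Q$-algebra, it has a residue field $k$ of some characteristic $p>0$.
The reduction map $\TA_n(R)\to\TA_n(k)$ does not increase degrees, and its image contains $e((x_2\cdots x_n)^{q-1})$ for all $q$.
So (b) would contradict Theorem~\ref{thm:main}.

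(c)$\Rightarrow$(a). This is Derksen's theorem, whose proof works over any $\Q$-algebra. Let $D=\la\Aff_n(R),e(x_2x_3)\ra$.
Take $u\in R[x_4,\ldots,x_n]$ and integers $b,c\geq 0$. By Lemma~\ref{lem:spare}, $M$ contains $x_3^{c+1}u$, and hence
$(x_3+tx_2^b)^{c+1}u$ for all $t\in\Q$. The coefficient of $t$ is $(c+1)x_2^bx_3^cu$. By Lemma~\ref{lem:module} we get
$x_2^bx_3^cu\in M$. Thus $M=P$ and $D=\TA_n(R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}
We first prove that $e(f)\in D_j$ implies $\lev(f)\leq j$. Form the groups $G_i$ over the algebraic closure of $k$.
Since $(n-1)p>n$, Theorem~\ref{thm:criterion} with $d=1$ shows that $\Aff_n(k)\subseteq G_0$.
The monomial in the definition of $D_j$ has level $j$; for $j=0$ this is where we use that $(p,n)\neq(2,3)$.
By Corollary~\ref{cor:level}, $D_j\subseteq G_j$, and $e(f)\in G_j$ implies $\lev(f)\leq j$.

For the converse let $M=M(D_j)$, which is a $k$-subspace of $P$. We must show that $M$ contains every monomial of level at most $j$.
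For a power $q$ of $p$ (possibly $q=1$) and a vector $b=(b_2,\ldots,b_n)$ of non-negative integers, put
$$Y_q(b)=\prod_{l=2}^n x_l^{\,qb_l+q-1}.$$
The monomials of level $i$ are exactly the $Y_{p^i}(b)$ such that $b_l+1\not\equiv 0\pmod p$ for some $l$.
Let $\varepsilon_2,\ldots,\varepsilon_n$ be the standard basis vectors.

\smallskip
\emph{Step 1: $x_2x_3\in M$, and $Y_{p^i}(\varepsilon_2)\in M$ for $0\leq i\leq j$.}
For $j=0$ this is clear, since $Y_1(\varepsilon_2)=x_2$. Let $j\geq 1$. By definition $M$ contains $Y=Y_{p^j}(\varepsilon_2)$,
and $M$ is stable under translations. Each exponent $m$ of $Y$ equals $p^j-1$ or $2p^j-1$. So by Lucas' theorem
$\binom{m}{c}\not\equiv0\pmod p$ for $0\leq c\leq m$. Substituting $x_l+t$ for $x_l$, one variable at a time, and using Lemma~\ref{lem:module},
we find that $M$ contains every monomial dividing $Y$. These include $x_2x_3$ and $Y_{p^i}(\varepsilon_2)$ for $i\leq j$.

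\smallskip
\emph{Step 2: Suppose that $Y_q(b)\in M$ and $b_l\not\equiv 0\pmod p$. Then $Y_q(b-\varepsilon_l+c)\in M$ for every non-negative vector $c$ with $c_l=0$.}
By Step~1 and Lemma~\ref{lem:spare}, $M$ is stable under the substitutions $x_l\mapsto x_l+t\,x_2^{c_2}\cdots x_n^{c_n}$, $t\in k$.
The coefficient of $t^q$ in the image of $Y_q(b)$ is
$$\binom{qb_l+q-1}{q}\,Y_q(b-\varepsilon_l+c).$$
By Lucas' theorem the binomial coefficient is congruent to $b_l$ modulo $p$. Now apply Lemma~\ref{lem:module}.

\smallskip
\emph{Step 3.} Fix $q=p^i$ with $i\leq j$. Step~2 with $b=\varepsilon_2$ gives $Y_q(c)\in M$ whenever $c_2=0$.
Permuting the variables, we get $Y_q(c)\in M$ whenever $c$ has a zero entry.
Now let $Y_q(b)$ have level $i$. Choose $l$ with $b_l+1\not\equiv0\pmod p$, and choose another index $m\in\{2,\ldots,n\}$.
The vector $b'=b+\varepsilon_l-b_m\varepsilon_m$ has a zero entry, so $Y_q(b')\in M$. Step~2, applied to $b'$ and $c=b_m\varepsilon_m$,
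gives $Y_q(b)\in M$.

Thus $M$ consists exactly of the polynomials of level at most $j$. Every polynomial has finite level and every level occurs,
so the last assertion of the theorem follows. \qed

\begin{Remark}
For odd $p$ we have $D_0=\la\Aff_n(k),e(x_2^2)\ra$, by Lemma~\ref{lem:spare} and the identity $2x_2x_3=(x_2+x_3)^2-x_2^2-x_3^2$.
So over an infinite field of odd characteristic, Derksen's generators produce $e(f)$ exactly when $f$ has no monomial whose exponents
in $x_2,\ldots,x_n$ are all congruent to $-1$ modulo $p$.
\end{Remark}

\subsection{Some concluding remarks}\label{sec:concluding}
The function $\Phi_q(g)$ is a polynomial in the coefficients of the terms of $g(x_1),\ldots,g(x_n)$ of degree less than $(n-1)q$.
Hence the automorphism in Theorem~\ref{thm:main} does not even lie in the Zariski closure of the group considered there.
For the same reason, its action on $B^n$, where
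$$B=k[x_1,\ldots,x_n]/(x_1,\ldots,x_n)^{(n-1)q},$$
differs from that of every element of this group. So for finite $k$ the failure of finite generation can be seen on points with
coordinates in finite local rings, although by \cite{MW} it cannot be seen on points with coordinates in finite fields.

We do not know whether the full group $\GA_n(k)$ has a generating set of bounded degree when $k$ has characteristic $p$ and $n\geq 3$.
By Theorem~\ref{thm:criterion} it has none if every polynomial automorphism is admissible. Admissibility does not follow from the Jacobian
condition alone. Indeed, the non-invertible endomorphism $x_1\mapsto x_1+x_1^p(x_2\cdots x_n)^{p-1}$ has Jacobian $1$, and
$$C\big(x_1^p(x_2\cdots x_n)^{p-1}\theta\big)=\eta$$
is not closed. On the other hand, by Proposition~\ref{prop:admissible} a non-admissible automorphism would be neither tame nor the reduction of an automorphism
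in characteristic zero. For any given automorphism, admissibility can be decided by checking \eqref{eq:condition}.

\end{document}
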